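\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{assumption}[equation]{Standing Assumption}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cat}{\operatorname{cat}_{\rm Am}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\UW}{\operatorname{UW}}
\newcommand{\MinVol}{\operatorname{MinVol}}

\begin{document}

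\begin{abstract}
We prove that a closed real analytic $n$-manifold of nonpositive curvature has amenable category $n+1-e$, where $e$ is the dimension of its Euclidean de Rham factor. The same holds for smooth metrics which are K\"ahler, and for smooth metrics in dimension $n\ge4$ when the fundamental group contains no $\Z^3$. It follows that such a manifold carries a metric which is locally collapsed, with respect to a lower Ricci curvature bound, exactly when $e>0$.
\end{abstract}

\title{Amenable Covers and Collapsing of Nonpositively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Overview}
Let $M$ be a closed manifold of nonpositive sectional curvature. If its universal cover has a Euclidean factor then one can collapse $M$ by shrinking that factor. In this paper we ask whether $M$ can collapse in any other way. The collapsed metric may be unrelated to the nonpositively curved one, and only its Ricci curvature is bounded below. The topological form of the question is to compute the amenable category of $M$. We answer both forms for three classes of manifolds, in all dimensions.

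In this introduction we first state the results and explain their background. We then sketch the proof and compare it with earlier work.

\subsection{Statement of results}
We use the following invariant, in the normalization of \cite{CLM}.

\begin{definition}
An open subset $U$ of a closed connected manifold $N$ is {\em amenable} if the fundamental group of each component of $U$ has amenable image in $\pi_1(N)$. The {\em amenable category} $\cat(N)$ is the least number of amenable open sets which cover $N$.
\end{definition}

In dimension $n$ one always has $\cat(N)\le n+1$. We say that $N$ {\em dominates} $M$ if both are closed connected oriented $n$-manifolds and there is a map $f:N\to M$ of nonzero degree. We also allow $N=M$ and $f=\mathrm{id}$, whether or not $M$ is orientable.

\begin{theorem}\label{main}
Let $M$ be a closed connected Riemannian $n$-manifold of nonpositive sectional curvature, and let $e$ be the dimension of the Euclidean de Rham factor of its universal cover. Assume one of the following.
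\begin{enumerate}
\item[(a)] The metric is real analytic.
\item[(b)] The metric is K\"ahler.
\item[(c)] $n\ge4$ and $\pi_1(M)$ has no subgroup isomorphic to $\Z^3$.
\end{enumerate}
Then $\cat(M)=n+1-e$. Moreover, $\cat(N)\ge n+1-e$ for every $N$ which dominates $M$.
\end{theorem}

The lower bound comes from two obstructions which hold for all smooth metrics. A flat in the universal cover is {\em periodic} if its stabilizer in $\pi_1(M)$ acts cocompactly on it. Its {\em parallel set} is the union of the flats parallel to it. We write $Z(A)$ for the centralizer of $A$ in $\pi_1(M)$, and $\cd$ for cohomological dimension.

\begin{theorem}\label{smooth}
Let $M$ be a closed connected Riemannian $n$-manifold of nonpositive sectional curvature, and let $N$ dominate $M$ by a map $f$. Suppose that for some $k\ge1$, $N$ has a cover of multiplicity at most $n+1-k$ by connected open sets $U$ with $f_*\pi_1(U)$ amenable. Then:
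\begin{enumerate}
\item The universal cover of $M$ is a union of parallel sets of periodic flats of dimension at least $k$. The Ricci tensor of $M$ has rank at most $n-k$ at every point.
\item There is a free abelian subgroup $A\subset\pi_1(M)$ with
$$\rank A+\cd Z(A)\ \ge\ n+k.$$
\end{enumerate}
In particular, if $\Ric<0$ at one point of $M$ then $\cat(M)=n+1$.
\end{theorem}

Before stating the application to collapsing, we fix the meaning of that word.

\begin{definition}
A closed Riemannian $n$-manifold $N$ is {\em locally $\epsilon$-collapsed} if for each $p\in N$ there is an $r>0$ such that $\Ric\ge-(n-1)r^{-2}$ on $B(p,r)$ and $\vol B(p,r)\le\epsilon r^n$.

The {\em Urysohn width} $\UW_m(N)$ is the infimum of the numbers $d$ for which $N$ has a continuous map to an $m$-dimensional simplicial complex with all fibers of diameter at most $d$.
\end{definition}

Recall also that $\MinVol(M)$ is the infimum of the volumes of the metrics on $M$ with $|\sec|\le1$.

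\begin{theorem}\label{collapse}
There is an $\epsilon=\epsilon(n)>0$ such that the following holds for every $M$ as in Theorem \ref{main}.
\begin{enumerate}
\item These conditions are equivalent: $e\ge1$; $\MinVol(M)=0$; $M$ is dominated by a locally $\epsilon$-collapsed manifold.
\item The least $m$ for which $M$ has a metric with $\Ric\ge-(n-1)$ and $\UW_m<\epsilon$ is $m=n-e$.
\end{enumerate}
\end{theorem}

Section \ref{entropy} has a further application, to minimal volume entropy.

\subsection{Motivation}
An amenable cover of multiplicity at most $n$ forces the simplicial volume $\|M\|$ to vanish \cite{Gromov}. Gromov conjectured that $\|M\|>0$ when $\sec\le0$ and $\Ric<0$; see \cite{CW}. This conjecture predicts that the amenable category is then maximal, which Theorem \ref{smooth} confirms.

Capovilla, L\"oh and Moraschini \cite{CLM} asked whether amenable category is monotone under maps of degree one. Theorem \ref{main} shows that it is, for all nonzero degrees, when the target is in one of the three classes.

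Finally, Gromov's gap conjecture \cite{Gromov} asserts that a sufficiently small minimal volume must be zero. For the three classes, Theorem \ref{collapse}(1) reaches this conclusion from a much weaker hypothesis. There is no upper curvature bound, the total volume is unrestricted, and the scale of the collapse may vary from point to point.

\subsection{Aspects of the proof}
\subsubsection{An example}
Take a nonpositively curved $3$-dimensional graph manifold with several Seifert pieces, each a local product over a surface of negative Euler characteristic. It has amenable category at most $3$, but $e=0$. Hence Theorem \ref{main} needs some hypothesis, and the restriction $n\ge4$ in (c) cannot be dropped. Both parts of Theorem \ref{smooth} are visible here, with $k=1$. The parallel sets of the Seifert fibers cover the universal cover, and the group $A$ of a splitting torus has $\rank A+\cd Z(A)=4$.

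\subsubsection{Outline}
We lift the cover so that $\Gamma=\pi_1(M)$ acts on its nerve with virtually abelian stabilizers, and we stratify the nerve by the rank of these stabilizers. A simplex of dimension at most $n-k$ whose stabilizer has rank less than $k$ contributes no homology in degree $n$. The fundamental class is therefore carried by the part where the rank is at least $k$ (Section \ref{strata}).

We use this in two ways. Convexity allows us to push that part into parallel sets, and a map which hits the fundamental class must be onto (Section \ref{parallel}). Alternatively, we map it to the complex of commensurability classes of abelian subgroups, where long chains require large rank (Section \ref{central}). Theorem \ref{main} is deduced in Section \ref{proofmain}, and Theorem \ref{collapse} in Section \ref{appl}.

\subsubsection{Earlier work}
The closest result is due to Cao, Cheeger and Rong \cite{CCR2}; see also \cite[Section 2]{Rong}. They proved that if $M$ is dominated by a manifold with a nontrivial F-structure, then every nonpositively curved metric on $M$ splits off a Euclidean factor locally, on an open dense set. The idea of forcing a local splitting by a degree argument is theirs. Together with Cheeger--Gromov theory, their theorem already gives Theorem \ref{collapse}(1) in case (a) for metrics collapsed with $|\sec|\le1$.

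An amenable cover comes with no local group actions, and neither does a collapse with only a lower Ricci bound. The new points here are the treatment of such covers, the sharp dependence on the multiplicity, and the centralizer bound.

Maximality of $\cat(M)$ was known wherever $\|M\|>0$ was known. This includes locally symmetric spaces of noncompact type \cite{LS} and manifolds with stronger Ricci-type negativity \cite{CW}. In dimension four, Kim, Lai and Wan \cite{KLW} recently showed that $\sec\le0$ and $\chi(M)=0$ imply $\MinVol(M)=0$. We use equivariant nerves as in L\"oh--Sauer \cite{LoSa}. The passage to commensurability classes is in the spirit of L\"uck--Weiermann \cite{LW}.

\subsubsection{What we do not prove}
Our results for general smooth metrics are partial. We do not show that the hypothesis of Theorem \ref{smooth} implies $\MinVol(M)=0$, nor the conjecture of Cao--Cheeger--Rong that their local splitting is abelian for F-structures of positive rank. We also do not prove Gromov's conjecture on simplicial volume.

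\section{Notation and conventions}
Throughout, $M=X/\Gamma$ is a closed connected Riemannian manifold of dimension $n\ge2$ with $\sec\le0$, and $X$ is its universal cover. Thus $\Gamma$ is torsion-free and $\cd\Gamma=n$. Homology has rational coefficients.

We only use $\Gamma$-simplicial complexes $\cK$ in which the stabilizer $\Gamma_\sigma$ of a simplex $\sigma$ fixes $\sigma$ pointwise. We put $B\cK=(X\times\cK)/\Gamma$, and write $\pi:B\cK\to M$ for the projection. If $\cL\subset\cK$ is an invariant subcomplex, the skeletal filtration gives a spectral sequence \cite[Chapter VII.7]{Brown}
\begin{equation}\label{ss}
E^1_{j,q}=\bigoplus_\sigma H_q(\Gamma_\sigma)\ \Longrightarrow\ H_{j+q}(B\cK,B\cL).
\end{equation}
Here $\sigma$ runs over representatives of the orbits of $j$-simplices not in $\cL$.

\section{Preliminaries}
We refer to \cite[Chapters II.2, II.6, II.7]{BH} for flats and their parallel sets.

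\subsection{Amenable subgroups}
Every amenable subgroup $H\subset\Gamma$ is finitely generated and virtually abelian \cite{AB}. Let $r$ be its rank. By the flat torus theorem, $H$ acts cocompactly on some $r$-flat $F\subset X$. Since $F/H$ is a closed aspherical $r$-manifold,
\begin{equation}\label{hd}
H_q(H)=0\quad\text{for }q>\rank H.
\end{equation}

Any two such flats are parallel, so the parallel set of $F$ depends only on $H$. We denote it by $P(H)$. It is closed and convex, and it is isometric to a product $\R^r\times Y$ whose $\R^r$-slices are the flats parallel to $F$. Clearly $\gamma P(H)=P(\gamma H\gamma^{-1})$ for $\gamma\in\Gamma$.

\begin{lemma}\label{nested}
If $H'\subset H$ then $P(H)\subset P(H')$.
\end{lemma}

\begin{proof}
A finite index subgroup $A\subset H$ acts on $F$ by translations. The group $A\cap H'$ acts cocompactly on an affine subspace $F'\subset F$. As $A\cap H'$ has finite index in $H'$, the parallel set of $F'$ is $P(H')$. Every slice of $P(H)=\R^r\times Y$ is a union of flats parallel to $F'$.
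\end{proof}

\begin{lemma}\label{fields}
The interior of $P(H)$ carries $\rank H$ parallel vector fields which are pointwise linearly independent.
\end{lemma}

\begin{proof}
We may assume that the interior is nonempty. The coordinate functions $t_i$ of the factor $\R^r$ are Lipschitz, and they are affine along geodesics in $P(H)$. Choose an interior point $p$ where they are all differentiable. Then $t_i(\exp_pv)=t_i(p)+dt_i(v)$ whenever $\exp_pv\in P(H)$. Thus $t_i$ is smooth on the interior, and its Hessian vanishes. The gradients are independent, as one sees by restricting the $t_i$ to a slice.
\end{proof}

\subsection{Commensurators}
For an amenable subgroup $H\subset\Gamma$, let $\operatorname{Comm}(H)$ be the group of elements $\gamma\in\Gamma$ for which $\gamma H\gamma^{-1}$ is commensurable with $H$.

\begin{lemma}\label{comm}
There is a free abelian subgroup $A\subset H$ of finite index such that $Z(A)$ has finite index in $\operatorname{Comm}(H)$.
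\end{lemma}

\begin{proof}
Huang and Prytu\l a \cite{HP} proved that, for a proper action on a Hadamard manifold, the commensurator of a semisimple virtually abelian subgroup $H$ is the normalizer of a finite index subgroup $H_0\subset H$. Let $A$ be the translation lattice of the Bieberbach group $H_0$. It is characteristic in $H_0$, hence normal in $\operatorname{Comm}(H)$. Conjugation preserves translation length, which is a Euclidean norm on $A$. So $\operatorname{Comm}(H)$ acts on $A$ through a finite group. The kernel of this action is $Z(A)$.
\end{proof}

\subsection{Small balls and small widths}
The next two results are needed only in Sections \ref{appl} and \ref{entropy}. The first is a rescaled form of the Margulis lemma of Kapovitch and Wilking.

\begin{theorem}[\cite{KW}]\label{margulis}
There is a $\mu=\mu(n)\in(0,\frac12]$ with the following property. If $N$ is a closed Riemannian $n$-manifold and $\Ric\ge-(n-1)r^{-2}$ on $B(p,r)$, then $\pi_1(B(p,\mu r))$ has virtually nilpotent image in $\pi_1(N)$.
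\end{theorem}

\begin{theorem}[\cite{Guth}]\label{guth}
There is a $\delta=\delta(n)>0$ with the following property. If all balls of radius $s$ in a closed Riemannian $n$-manifold $N$ have volume less than $\delta s^n$, then $\UW_{n-1}(N)\le s$.
\end{theorem}

If $\UW_m(N)<d$, then $N$ has a cover of multiplicity at most $m+1$ by connected open sets of diameter less than $d$. To get one, pull back the open stars of a fine subdivision of the target complex and take components.

\section{Standing assumptions}
We now begin the proof of Theorem \ref{smooth}. If $N=M$ is not orientable, we pass to the orientation cover and pull back the open cover. This does not change $X$, and it can only make centralizers smaller. Passing also to a finite subcover, we may assume the following through Section \ref{central}.

\begin{assumption}
The manifolds $M$ and $N$ are oriented, and $f:N\to M$ has nonzero degree. The family $\cU$ is a finite cover of $N$, of multiplicity at most $n+1-k$, by connected open sets whose fundamental groups have amenable image in $\Gamma$.
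\end{assumption}

\section{Stratification of the nerve}\label{strata}
Let $\widehat N\to N$ be the pullback of the covering $X\to M$ by $f$, and let $\widehat f:\widehat N\to X$ be the resulting $\Gamma$-map. The components of the preimages of the sets $U\in\cU$ cover $\widehat N$. Let $\cN$ be the nerve of this cover, with vertices labeled by $U$ and the component. Then $\dim\cN\le n-k$.

The stabilizer of a vertex over $U$ is conjugate to the image of $\pi_1(U)$. The vertices of a simplex lie over distinct members of $\cU$, so its stabilizer fixes each of them. Thus all of the groups $\Gamma_\sigma$ are amenable.

A partition of unity subordinate to $\cU$ defines a $\Gamma$-map $\phi:\widehat N\to\cN$. The pair $(\widehat f,\phi)$ descends to a map $N\to B\cN$ whose composition with $\pi$ is $f$.

\begin{definition}
Let $\cN_k$ be the union of the simplices $\sigma$ of $\cN$ with $\rank\Gamma_\sigma\ge k$.
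\end{definition}

Passing to a face can only enlarge the stabilizer, so $\cN_k$ is an invariant subcomplex consisting of exactly these simplices.

\begin{proposition}\label{carry}
The map $\pi_*:H_n(B\cN_k)\to H_n(M)$ is nonzero.
\end{proposition}

\begin{proof}
Apply (\ref{ss}) to the pair $(\cN,\cN_k)$. By (\ref{hd}), a nonzero term $E^1_{j,q}$ has $j\le n-k$ and $q\le k-1$, so $j+q\le n-1$. Hence $H_n(B\cN,B\cN_k)=0$, and $H_n(B\cN_k)\to H_n(B\cN)$ is onto. Since $f$ factors through $\pi:B\cN\to M$ and $\deg f\ne0$, the proposition follows.
\end{proof}

\section{Covering by parallel sets}\label{parallel}
In this section we prove part (1) of Theorem \ref{smooth}. Put
$$S=\bigcup_{\sigma\subset\cN_k}P(\Gamma_\sigma).$$
This is a $\Gamma$-invariant subset of $X$.

\begin{lemma}\label{push}
The map $\pi:B\cN_k\to M$ is homotopic to a map with image in $S/\Gamma$.
\end{lemma}

\begin{proof}
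For a simplex $\sigma$ of $\cN_k$, let $b_\sigma$ be its barycenter and let $\operatorname{pr}_\sigma:X\to P(\Gamma_\sigma)$ be the nearest point projection. Then $\operatorname{pr}_{\gamma\sigma}(\gamma x)=\gamma\operatorname{pr}_\sigma(x)$.

A point $z\in\cN_k$ can be written uniquely as $z=\sum_{i=0}^jt_ib_{\sigma_i}$, where $\sigma_0\subsetneq\dots\subsetneq\sigma_j$, $t_i>0$ and $\sum t_i=1$. For $x\in X$, let $\Phi(x,z)$ be the center of mass of the points $\operatorname{pr}_{\sigma_i}(x)$ with weights $t_i$. This defines a continuous $\Gamma$-map $\Phi:X\times\cN_k\to X$.

Since $\Gamma_{\sigma_j}\subset\Gamma_{\sigma_i}$, Lemma \ref{nested} puts all of the points $\operatorname{pr}_{\sigma_i}(x)$ in the closed convex set $P(\Gamma_{\sigma_j})$. Their center of mass lies there too, so $\Phi$ takes values in $S$. The geodesics from $x$ to $\Phi(x,z)$ give an equivariant homotopy from the projection $X\times\cN_k\to X$ to $\Phi$.
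\end{proof}

The complement of a point in $M$ has no homology in degree $n$. Proposition \ref{carry} and Lemma \ref{push} therefore give $S=X$, which is the first assertion of part (1).

Now $S$ is a countable union of closed sets. By Baire's theorem, the union of their interiors is dense. Lemma \ref{fields} gives the following.

\begin{proposition}\label{dense}
Each point of an open dense subset of $X$ has a neighborhood with $k$ pointwise independent parallel vector fields.
\end{proposition}

A parallel vector field lies in the kernel of the Ricci tensor. Hence $\rank\Ric\le n-k$ on a dense set, and by continuity everywhere. This proves part (1). The last sentence of Theorem \ref{smooth} is the case $N=M$, $k=1$.

\section{Centralizers}\label{central}
We now prove part (2) of Theorem \ref{smooth}. Consider the commensurability classes $[H]$ of amenable subgroups of $\Gamma$ of rank at least $k$. Order them by declaring that $[H']\le[H]$ if a finite index subgroup of $H'$ lies in $H$. If $[H']<[H]$ then $\rank H'<\rank H$. Let $\cC$ be the order complex of this poset, with $\Gamma$ acting by conjugation.

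The assignment $\sigma\mapsto[\Gamma_\sigma]$ is equivariant and reverses inclusions. It defines a simplicial $\Gamma$-map from the barycentric subdivision of $\cN_k$ to $\cC$. So $\pi:B\cN_k\to M$ factors through $B\cC$, and Proposition \ref{carry} implies that $H_n(B\cC)\ne0$.

By (\ref{ss}) with $\cL=\emptyset$, some simplex $[H_0]<\dots<[H_j]$ of $\cC$ has a stabilizer $G$ with $H_{n-j}(G)\ne0$. In particular, $\cd G\ge n-j$. The ranks increase strictly along the chain, so $\rank H_j\ge k+j$.

Apply Lemma \ref{comm} to $H_j$ to obtain a subgroup $A$. We have $G\subset\operatorname{Comm}(H_j)$. As $\cd\Gamma<\infty$, passing to a finite index subgroup does not change cohomological dimension. Hence
$$\cd Z(A)=\cd\operatorname{Comm}(H_j)\ge\cd G\ge n-j.$$
Adding this to $\rank A\ge k+j$ completes the proof of Theorem \ref{smooth}.

\section{Proof of Theorem \ref{main}}\label{proofmain}

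\subsection{The lower bound}
\begin{proposition}\label{kle}
Suppose that the hypotheses of Theorem \ref{smooth} hold, and that $M$ satisfies (a), (b) or (c). Then $k\le e$.
\end{proposition}

\begin{proof}
(a). On a simply connected real analytic Riemannian manifold, a Killing field defined on a connected open set extends globally \cite{Nomizu}. Thus the $k$ local parallel fields of Proposition \ref{dense} extend to Killing fields on $X$. They are parallel everywhere by analyticity, and hence independent everywhere. The de Rham theorem gives $e\ge k$.

(b). Liu \cite{Liu} proved that the universal cover of a closed K\"ahler manifold with nonpositive bisectional curvature splits off a flat factor whose codimension is the maximal rank of $\Ric$. By Theorem \ref{smooth}(1), this rank is at most $n-k$.

(c). Take $A$ as in Theorem \ref{smooth}(2). Since $\cd Z(A)\le n$ and $\Gamma$ has no $\Z^3$, the rank of $A$ is $1$ or $2$.

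Suppose that it is $2$. Then $\cd Z(A)\ge n+k-2\ge3$, so $Z(A)/A$ is infinite. The centralizer acts cocompactly on the minimal set $\R^2\times Y$ of $A$, and $Z(A)/A$ acts properly and cocompactly on the CAT(0) space $Y$; see \cite{BH,Ruane}. By Swenson's theorem \cite{Swenson}, an infinite group with such an action has an element of infinite order. A lift of that element generates, together with $A$, a copy of $\Z^3$. This is a contradiction.

Thus $\rank A=1$, which forces $k=1$ and $\cd Z(A)=n$. An infinite index subgroup of $\Gamma$ is the fundamental group of an open aspherical $n$-manifold, and so has cohomological dimension less than $n$. Hence $Z(A)$ has finite index. The displacement function of a generator of $A$ is convex and $Z(A)$-invariant. It is therefore bounded, and hence constant. So $X$ is a union of parallel axes of this generator, and $e\ge1$.
\end{proof}

Let $N$ dominate $M$, and put $k=n+1-\cat(N)$. If $k\ge1$, the components of an optimal amenable cover satisfy the hypothesis of Theorem \ref{smooth}. In all cases, then, $k\le e$. That is, $\cat(N)\ge n+1-e$.

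\subsection{The upper bound}\label{upper}
This part is standard, and does not use (a), (b) or (c). Write $X=\R^e\times X'$. The group $\Gamma$ preserves this splitting. By Eberlein's theorem \cite{Eberlein}, the elements of $\Gamma$ which translate $\R^e$ and act trivially on $X'$ form a lattice $L\cong\Z^e$.

For a compact set $C\subset X'$, the quotient $(\R^e\times C)/L$ is compact. So the set of $\gamma\in\Gamma$ with $\gamma C\cap C\ne\emptyset$ is a finite union of cosets of $L$. It follows that $O=X'/\Gamma$ is a compact orbifold of dimension $n-e$. Each point stabilizer $\Gamma_y$, for $y\in X'$, contains $L$ with finite index. If $B\subset X'$ is a small ball about $y$, then the preimage of its image under the projection $M\to O$ is $(\R^e\times B)/\Gamma_y$. This set is amenable.

Triangulate $O$ so finely that every open star lies in the image of such a ball. For $0\le i\le n-e$, let $V_i$ be the union of the open stars, in the barycentric subdivision, of the barycenters of the $i$-simplices. For fixed $i$ these stars are disjoint. The preimages of the $V_i$ thus form a cover of $M$ by $n+1-e$ amenable sets. This proves Theorem \ref{main}.

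\section{Application to collapsing}\label{appl}
We first obtain amenable covers from collapsed metrics. For local collapse we work at the curvature scale, as in Perelman's theorem on $3$-manifolds \cite{Perelman}. The use of a slowly varying scale function to reduce local collapse to uniform collapse follows Kleiner--Lott \cite{KL}.

\begin{proposition}\label{covers}
There is an $\epsilon=\epsilon(n)>0$ such that the following holds for every closed connected Riemannian $n$-manifold $(N,g)$.
\begin{enumerate}
\item If $\Ric\ge-(n-1)$ and $\UW_m(N)<\epsilon$, then $N$ has an amenable open cover of multiplicity at most $m+1$.
\item If $N$ is locally $\epsilon$-collapsed, then it has an amenable open cover of multiplicity at most $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1). Take $\epsilon\le\mu$. An open set of diameter less than $\epsilon$ lies in a ball of radius $\mu$, and so is amenable by Theorem \ref{margulis}.

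(2). If $\Ric\ge0$ everywhere, then $N$ itself is amenable by Theorem \ref{margulis} with $r$ large. Otherwise, let $R_p\in(0,\infty)$ be the largest $r$ such that $\Ric\ge-(n-1)r^{-2}$ on $B(p,r)$.

The function $R$ is $1$-Lipschitz. Indeed, if $d=d(p,q)<R_p$ then $B(q,R_p-d)\subset B(p,R_p)$, which shows that $R_q\ge R_p-d$. The radius $r$ in the definition of local collapse is at most $R_p$. The Bishop--Gromov inequality therefore gives
$$\vol B(p,R_p)\le C\epsilon R_p^n,\qquad C=C(n).$$

Choose a smooth function $\rho$ with $\frac34R\le\rho\le\frac54R$, and put $g'=\rho^{-2}g$. On $B(p,\frac12R_p)$ we have $\frac14R_p\le\rho\le2R_p$. Consequently, for $t\le\frac14$ the $g'$-balls satisfy
\begin{equation}\label{balls}
B'(p,t)\subset B(p,2tR_p)\quad\text{and}\quad\vol_{g'}B'(p,t)\le4^nC\epsilon.
\end{equation}

Put $s=\mu/4$, and take $\epsilon$ so small that $4^nC\epsilon<\delta s^n$. By Theorem \ref{guth}, $\UW_{n-1}(N,g')\le s$. So $N$ has an open cover of multiplicity at most $n$ by sets of $g'$-diameter less than $2s$. By (\ref{balls}), each of these sets lies in a ball $B(p,\mu R_p)$. It is amenable by Theorem \ref{margulis}.
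\end{proof}

\begin{proof}[Proof of Theorem \ref{collapse}]
Take $\epsilon$ as in Proposition \ref{covers}. Rescale $M$ so that $|\sec|\le1$. For $t>0$, the metric $t^2g_{\R^e}+g_{X'}$ descends to a metric $g_t$ on $M$, which again has $|\sec|\le1$. Its volume is $t^e\vol(M)$. The fibers of the map $M\to O$ of Subsection \ref{upper} have $g_t$-diameter at most a constant times $t$.

(1). If $e\ge1$, the metrics $g_t$ show that $\MinVol(M)=0$. If $\MinVol(M)=0$, then $M$ has a locally $\epsilon$-collapsed metric, with $r=1$ at every point. If a locally $\epsilon$-collapsed manifold dominates $M$, then Proposition \ref{covers}(2) and Proposition \ref{kle} give $e\ge1$.

(2). For small $t$ we have $\UW_{n-e}(M,g_t)<\epsilon$. Conversely, suppose that $m<n$ and that some metric on $M$ has $\Ric\ge-(n-1)$ and $\UW_m<\epsilon$. Proposition \ref{covers}(1) and Proposition \ref{kle}, with $k=n-m$, give $m\ge n-e$.
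\end{proof}

For an arbitrary smooth metric with $\sec\le0$, Proposition \ref{covers} can be combined with Theorem \ref{smooth} instead. For example, if $\Ric<0$ at one point of $M$, then no locally $\epsilon$-collapsed manifold dominates $M$. Under the bound $|\sec|\le1$, the corresponding statement is the generalized Margulis lemma of \cite{CCR2}.

\section{Minimal volume entropy}\label{entropy}
Let $h(g)$ denote the exponential growth rate of the volumes of balls in the universal cover of $(N,g)$. Gromov's conjecture on simplicial volume would imply a positive lower bound for $h(g)^n\vol(N,g)$ \cite{Gromov}. We obtain such a bound when $\Gamma$ is linear. The deduction from Theorem \ref{smooth} follows the method of Babenko and Sabourau \cite{BS}.

\begin{corollary}
Suppose that $\Gamma$ embeds in $GL_d$ over some field. Assume either that $\Ric<0$ at some point of $M$, or that $M$ is as in Theorem \ref{main} with $e=0$. Then every Riemannian manifold $(N,g)$ which dominates $M$ satisfies
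$$h(g)^n\vol(N,g)\ge c(n,d)>0.$$
\end{corollary}

\begin{proof}
Define $s$ by $\delta s^n=2\vol(N,g)$. By Theorem \ref{guth}, $N$ has a cover of multiplicity at most $n$ by connected open sets of diameter less than $2s$. By Theorem \ref{smooth} or Proposition \ref{kle}, one of these sets has a fundamental group with nonamenable image in $\Gamma$. The same is then true of some ball $B(p,2s)$.

The fundamental group of this ball is generated by loops at $p$ of length less than $5s$. Let $T\subset\Gamma$ be the set of elements represented by all such loops in $N$. It is finite and symmetric, contains the identity, and generates a nonamenable group.

By Breuillard's strong Tits alternative \cite{Breuillard}, there is an $\ell=\ell(d)$ such that $T^\ell$ contains two free generators of a free group. So there are at least $3^j$ homotopy classes of loops at $p$ of length at most $5\ell sj$. Hence $h(g)\ge\log3/(5\ell s)$, and the corollary follows from the definition of $s$.
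\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} S. Adams and W. Ballmann, Amenable isometry groups of Hadamard spaces, Math. Ann. 312 (1998).
\bibitem{BS} I. Babenko and S. Sabourau, Minimal volume entropy and fiber growth, arXiv:2102.04551.
\bibitem{Breuillard} E. Breuillard, A strong Tits alternative, arXiv:0804.1395.
\bibitem{BH} M. Bridson and A. Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{Brown} K. Brown, {\em Cohomology of groups}, Springer, 1982.
\bibitem{CCR2} J. Cao, J. Cheeger and X. Rong, Local splitting structures on nonpositively curved manifolds and semirigidity in dimension 3, Comm. Anal. Geom. 12 (2004).
\bibitem{CLM} P. Capovilla, C. L\"oh and M. Moraschini, Amenable category and complexity, Algebr. Geom. Topol. 22 (2022).
\bibitem{CW} C. Connell and S. Wang, Some remarks on the simplicial volume of nonpositively curved manifolds, Math. Ann. 377 (2020).
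\bibitem{Eberlein} P. Eberlein, Euclidean de Rham factor of a lattice of nonpositive curvature, J. Differential Geom. 18 (1983).
\bibitem{Gromov} M. Gromov, Volume and bounded cohomology, Publ. Math. IH\'ES 56 (1982).
\bibitem{Guth} L. Guth, Volumes of balls in Riemannian manifolds and Uryson width, J. Topol. Anal. 9 (2017).
\bibitem{HP} J. Huang and T. Prytu\l a, Commensurators of abelian subgroups in CAT(0) groups, Math. Z. 296 (2020).
\bibitem{KW} V. Kapovitch and B. Wilking, Structure of fundamental groups of manifolds with Ricci curvature bounded below, arXiv:1105.5955.
\bibitem{KLW} I. Kim, X. Lai and X. Wan, Vanishing of simplicial volume for closed nonpositively curved four-manifolds with zero Euler characteristic, arXiv:2612.26732.
\bibitem{KL} B. Kleiner and J. Lott, Locally collapsed 3-manifolds, Ast\'erisque 365 (2014).
\bibitem{LS} J.-F. Lafont and B. Schmidt, Simplicial volume of closed locally symmetric spaces of non-compact type, Acta Math. 197 (2006).
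\bibitem{Liu} G. Liu, Compact K\"ahler manifolds with nonpositive bisectional curvature, Geom. Funct. Anal. 24 (2014).
\bibitem{LoSa} C. L\"oh and R. Sauer, Bounded cohomology of amenable covers via classifying spaces, Enseign. Math. 66 (2020).
\bibitem{LW} W. L\"uck and M. Weiermann, On the classifying space of the family of virtually cyclic subgroups, Pure Appl. Math. Q. 8 (2012).
\bibitem{Nomizu} K. Nomizu, On local and global existence of Killing vector fields, Ann. of Math. 72 (1960).
\bibitem{Perelman} G. Perelman, Ricci flow with surgery on three-manifolds, arXiv:math/0303109.
\bibitem{Rong} X. Rong, Collapsed Riemannian manifolds with bounded sectional curvature, Proc. ICM Beijing 2002, Vol. II.
\bibitem{Ruane} K. Ruane, Dynamics of the action of a CAT(0) group on the boundary, Geom. Dedicata 84 (2001).
\bibitem{Swenson} E. Swenson, A cut point theorem for CAT(0) groups, J. Differential Geom. 53 (1999).
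\end{thebibliography}

\end{document}
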